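# Nice diagrams and a stable homotopy type for sutured Floer homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** From a nice Heegaard diagram of a balanced sutured manifold with $H_2=0$ we construct a finite spectrum whose homology is sutured Floer homology over $\mathbb Z$. We prove that its homotopy type is a topological invariant. This includes $\widehat{HF}$ of every rational homology sphere. Up to suspension, every finite spectrum occurs as the invariant of some sutured manifold.

## 1. Introduction

Heegaard Floer theory assigns homology groups to three-manifolds, knots and sutured manifolds. Cohen, Jones and Segal [CJS] asked when a Floer homology is the homology of a spectrum built from the same data. In the Heegaard setting, the problem is to build a spectrum from a Heegaard diagram and to show that it does not depend on the diagram.

Previous constructions concern links in $S^3$ and use the grid complex of [MOS]. Sarkar [S1] proved that intervals in the poset of grid generators are shellable, and asked what further property of the poset would supply framings. His thesis [S2] attaches spectra to grids and proves partial invariance statements. Manolescu and Sarkar [MS] constructed a spectrum for each grid by obstruction theory, and conjectured that it is a link invariant. Gauge theory provides an invariant spectrum for closed rational homology spheres [Ma]. Its homology is $\widehat{HF}$, by [LM] and the isomorphism between monopole and Heegaard Floer homology, but it is not defined from a Heegaard diagram and does not cover sutured manifolds.

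Baker, Grigsby and Hedden [BGH] carried grid combinatorics to lens spaces by tiling a Heegaard torus with parallelograms and computing in its covers. We work with a similar geometry on the nice diagrams of Sarkar and Wang [SW]. Such a diagram is flat away from its boundary, apart from cone points of angle $\pi$, so its domains can be developed into the plane. We also lift each attaching circle to its universal cover. The main result is the following.

**Theorem 1.1.** *Let $(M,\gamma)$ be a connected balanced sutured manifold with $H_2(M;\mathbb Z)=0$, and let $\mathfrak s\in\mathrm{Spin}^c(M,\gamma)$. The combinatorial construction of Section 2 produces a finite spectrum $\mathcal X(M,\gamma,\mathfrak s)$ with*
$$\widetilde H_*(\mathcal X(M,\gamma,\mathfrak s);\mathbb Z)\cong SFH(M,\gamma,\mathfrak s;\mathbb Z).$$
*Up to suspension, its homotopy type depends only on $(M,\gamma,\mathfrak s)$.*

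The suspension is fixed by any integer lift of the relative grading on $SFH$. The complement of a ball in a rational homology sphere $Y$ gives a spectrum for $\widehat{HF}(Y,\mathfrak s)$. Knot exteriors in $Y$ give spectra for $\widehat{HFK}(Y,K)$, including the lens space knots of [BGH].

A wedge of Moore spectra would also be an invariant with the right homology. Our second theorem shows that $\mathcal X$ contains more information.

**Theorem 1.2.** *Up to suspension, every finite spectrum is homotopy equivalent to some $\mathcal X(M,\gamma,\mathfrak s)$.*

For example, $\mathbb{CP}^2$ and $S^2\vee S^4$ both occur.

**Remark 1.3.** We do not compare $\mathcal X$ with the spectra of [Ma] or [MS], and we do not treat naturality or the case $H_2(M)\ne0$. The definition of $\mathcal X$ is combinatorial, but the proof uses the known invariance of filtered Floer complexes.

### 1.1. Outline

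Section 2 gives the construction, which rests on three propositions.

- Proposition 2.2 says that, when all attaching curves are arcs, intervals in the poset of generators are spheres. A set of generators with a lower bound therefore defines a cell complex.
- Proposition 2.4 says that adding arcs supplies a lower bound, and that the resulting spectrum is an isotopy invariant.
- Proposition 2.6 passes from arcs to circles and gives invariance under all Heegaard moves.

Section 3 collects background. Sections 4 and 5 prove the two theorems.

## 2. Combinatorial description of $\mathcal X(M,\gamma,\mathfrak s)$

**Definition 2.1.** A *diagram* $H=(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ consists of a compact connected oriented surface with nonempty boundary and two transverse families of $n$ disjoint curves, the two *colors*. Each curve is a circle or a properly embedded arc. Every component of $\Sigma-\boldsymbol\alpha$ and of $\Sigma-\boldsymbol\beta$ must meet $\partial\Sigma$.

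A component of $\Sigma-\boldsymbol\alpha-\boldsymbol\beta$ is an *outer region* if it meets $\partial\Sigma$, and an *inner region* otherwise. The diagram is *nice* if every inner region is a bigon or a square. It is an *arc diagram* if it has no circles.

Diagrams without arcs are the balanced diagrams of [J1]. Any diagram becomes one when each arc is closed up through a band attached to $\partial\Sigma$, and we use this to apply Floer theory. Isotopies fix a neighborhood of $\partial\Sigma$ and keep curves of the same color disjoint.

### 2.1. The poset

A *generator* is a set of $n$ points of $\boldsymbol\alpha\cap\boldsymbol\beta$, one on each curve. A *domain* from $x$ to $y$ is an integer combination $D$ of inner regions with $\partial(\partial D\cap\boldsymbol\alpha)=y-x$. Since $H_2(M)=0$, there is at most one such domain $D(x,y)$. All diagrams below have this property.

Generators joined by a domain lie in the same *class*, and classes correspond to $\mathrm{Spin}^c$ structures. Let $P(H,\mathfrak s)$ be the class $\mathfrak s$, ordered by
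$$x\ge y\iff D(x,y)\ge0.$$
Write $\mu$ for the Maslov grading. A subset of a poset is *convex* if it contains everything between any two of its elements.

**Proposition 2.2.** *In a nice arc diagram, the order complex of each open interval $(y,x)$ is a PL sphere of dimension $\mu(x)-\mu(y)-2$.*

Fix a generator $z$ in such a diagram. Let $Y_z$ be the unreduced suspension of the order complex of $\{u:u>z\}$, based at one pole. By the proposition, $Y_z$ has one cell of dimension $\mu(u)-\mu(z)$ for each $u\ge z$, where the cell of $z$ is the other pole.

If $W$ is convex with lower bound $z$, take the smallest subcomplex containing the cells of $W$ and collapse its other cells. Let $X(W;z)$ be the suspension spectrum of this quotient, shifted by $\mu(z)$.

### 2.2. Completions

**Definition 2.3.** An *extension* $H^+$ of $H$ is formed as follows. Choose half-disks along $\partial\Sigma$ that miss the curves of $H$. Inside them, place equally many new $\alpha$ and $\beta$ arcs, and choose a generator $w$ for these arcs. Then isotope the new arcs, fixing a neighborhood of $w$.

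The map $x\mapsto x\cup w$ identifies $P(H,\mathfrak s)$ with a subset $W$ of a class of $H^+$. This subset consists of the $u$ for which $D(x\cup w,u)$ vanishes near $w$, so it is convex. A *completion* of a nice arc diagram is a nice extension together with a lower bound $z$ for $W$.

**Proposition 2.4.** *Every nice arc diagram has a completion. The homotopy type of $X(H,\mathfrak s):=X(W;z)$ depends only on $\mathfrak s$ and the isotopy class of $H$.*

### 2.3. Unrolling circles

**Definition 2.5.** *Tails* for a circle are two arcs joining its two sides to $\partial\Sigma$. They must otherwise miss the curves and tails of the same color. A diagram with tails for all circles is *nice* if the diagram is nice and the tails are disjoint and lie in outer regions. To *unroll* a circle $c$, replace it by an arc that enters along one tail, spirals many times in a thin annulus about $c$, and leaves along the other tail.

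This adapts the winding used for large surgeries in [OS]; compare also [LY].

View the spiral as an interval in the universal cover of $c$. Lift the $c$-component of one generator $x_0$ to the spiral. Following $\partial D(x_0,x)$ then lifts the $c$-component of every $x\in P(H,\mathfrak s)$. If this point lies in the spiral, we say that $x$ *fits*, and we obtain a generator $\hat x$ of the new diagram $\hat H$.

The $\hat x$ lie in one class $\hat{\mathfrak s}$, called a *lift* of $\mathfrak s$. When all generators fit, the *depth* of the lift is the least number of turns from a lifted point to an end of the spiral. If several circles are unrolled, we take the least of their depths.

**Proposition 2.6.** *Let $H$ be a nice diagram with tails for $(M,\gamma)$, and unroll all its circles. For all sufficiently deep lifts, $X(\hat H,\hat{\mathfrak s})$ has the same homotopy type, which depends only on $(M,\gamma,\mathfrak s)$.*

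This homotopy type is $\mathcal X(M,\gamma,\mathfrak s)$. For an empty class we take a point.

## 3. Background on sutured Floer homology and filtered spectra

### 3.1. The Floer complex

The complex $CF(H,\mathfrak s)$ is free on $P(H,\mathfrak s)$, and its homology is $SFH$ [J1]. We use the integral theory of [AM]. As there are no periodic domains, the signs are unique up to changing signs of generators. For an extension, the subquotient of $CF(H^+)$ spanned by $W$ is $CF(H,\mathfrak s)$, since its holomorphic curves are constant at $w$.

We need three standard facts.

**(H1)** Call an embedded bigon or rectangle from $x$ a *polygon* if it contains no points of $x$ besides its corners. In a nice diagram each polygon has index one and contributes $\pm1$ to the differential. No other domain contributes [SW, §3], [J2, §7].

**(H2)** Any two balanced diagrams for $(M,\gamma)$ are related by diffeomorphisms, isotopies, handleslides and (de)stabilizations [J1]. Using handleslides, one may place the stabilizations near $\partial\Sigma$.

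**(H3)** A finite set $Z$ of points off the curves gives a filtration $h:P(H,\mathfrak s)\to\mathbb Z^Z$, where $h(x)-h(y)$ lists the multiplicities of $D(x,y)$ at $Z$. Isotopies and handleslides in $\Sigma-Z$ induce filtered chain homotopy equivalences. This is the usual invariance proof [OS, AM]: the maps and homotopies count holomorphic curves, whose multiplicities are nonnegative.

If $Z$ meets every inner region, then $h$ is an embedding of posets.

**Lemma 3.1.** *Unroll a circle of any diagram, in a sufficiently thin annulus. The $\hat x$ are exactly the generators in $\hat{\mathfrak s}$ with no point on a tail. The correspondence $x\leftrightarrow\hat x$ preserves the order, the grading, multiplicities outside the annulus, and the coefficients of the differential. Unrolling preserves niceness.*

*Proof.* Collapsing the annulus turns a domain between such generators into a domain of $H$. Conversely, the lift of $\partial D(x,y)$ is homotopic to it, so it bounds a domain that agrees with $D(x,y)$ outside the annulus. The lifted boundary crosses each transversal of the annulus in only one direction. The new multiplicities therefore lie between old ones, and positivity is preserved.

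The spiral is a $C^\infty$-small perturbation of an interval covering $c$. Thus indices agree, and the regular index one curves persist with their signs. Gromov compactness excludes further curves. In the nice case, the new inner regions are the squares between successive turns. ∎

### 3.2. Nice diagrams

A tail of $c$ *starts from a tip* if the region across $c$ from its initial point is a bigon. That bigon is the *tip*.

**Lemma 3.2.** *A diagram with tails can be made nice by an isotopy whose curves avoid a given finite set $Z$. For one chosen circle $c$, both tails can be made to start from tips.*

*Proof.* Assume that $c$ is an $\alpha$ circle. All moves will be thin finger moves, so they can avoid $Z$. Push a finger of the opposite color across each tail, closer to $\partial\Sigma$ than any other crossing. Then push each circle along its tails to just beyond these fingers. The tails are now disjoint, lie in outer regions, and start from tips adjacent to squares.

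Apply the Sarkar–Wang algorithm to the $\beta$ curves ([SW, §4]; see [J2, Theorem 6.4] for surfaces with boundary). It uses a handleslide only when a finger follows one side of an entire $\beta$ circle through inner regions. Both sides of each $\beta$ circle border outer regions, so this never happens. The same observation appears in [Pl].

Fingers stop on entering outer regions, so they can avoid the tails and cannot enter the tips of $c$. Nor does a finger start at such a tip. The first step of the algorithm pushes into regions that are not disks. The second pushes into regions separated from $\partial\Sigma$ by more $\beta$ edges than the region behind the finger. The neighbor of a tip is of neither kind. ∎

### 3.3. Filtered spectra

A *filtered spectrum* is a finite CW spectrum $F$ whose cells $e$ have levels $h(e)\in\mathbb Z^Z$, with each $e$ attached to cells of level at most $h(e)$. Every convex set $A\subset\mathbb Z^Z$ determines a subquotient $F(A)$. The next lemma is a form of the classical carrier lemma.

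**Lemma 3.3.** *Let $F,F'$ have filtered chain homotopy equivalent cellular complexes, with all levels at least $a$. Suppose that $F$ has exactly one cell at level $a$, and that $F([a,h(e)])$ is acyclic for every other cell $e$ of $F$. Then there is a filtered map $F\to F'$ which is an equivalence at level $a$. It is unique up to sign and filtered homotopy, and it induces an equivalence $F(A)\to F'(A)$ for every convex $A$.*

*Proof.* By homology, $F'(\{a\})$ is a sphere and each $F'([a,h(e)])$ with $h(e)\ne a$ is contractible. Choose an equivalence on the bottom cell. Extend cell by cell, sending $e$ into $F'([a,h(e)])$. Homotopies extend in the same way.

The same induction on chains shows that the induced chain map is filtered homotopic, up to sign, to the given equivalence. It is therefore a homology isomorphism on every subquotient. ∎

## 4. Proof of Theorem 1.1

### 4.1. Intervals and the proof of Proposition 2.2

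Fix a nice arc diagram. Make each square region a unit square, and each bigon the quotient of a unit square by its central half-turn. Extend this structure over a thin neighborhood of the curves, with $\boldsymbol\alpha$ horizontal and $\boldsymbol\beta$ vertical.

A *chart* is a map $\phi$ from a planar set to $\Sigma$ which preserves this structure and the orientation, and sends integer points to $\boldsymbol\alpha\cap\boldsymbol\beta$. It need not be injective. We speak of $x$-points, cone points and multiplicities in the plane by pulling back. Cone points have half-integer coordinates. A *box* is a rectangle in a chart with sides parallel to the axes.

We use three observations.

1. A horizontal or vertical segment contains at most one $x$-point, because the curves are embedded arcs. It contains at most one cone point, because a row or column joining two bigons would be a component of $\Sigma-\boldsymbol\alpha$ or $\Sigma-\boldsymbol\beta$ missing $\partial\Sigma$.
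2. If two points have the same image, then locally $\phi g=\phi$ for a translation or half-turn $g$ taking one to the other. This identity continues along any path which lies in the chart together with its image under $g$. If it continues to the center of a half-turn, that center is a cone point.
3. For $D=D(x,y)$ and a box with corners off the curves,
$$D(NE)+D(SW)-D(NW)-D(SE)=\#\{x\text{-points inside}\}-\#\{y\text{-points inside}\}.$$

For grids, the following is [MS, Lemma 2.1].

**Lemma 4.1.** *If $x>y$, there is a polygon $r$ from $x$ with $r\le D=D(x,y)$.*

*Proof.* Call a box *positive* if $D>0$ inside it and its SW and NE corners are $x$-points. Call it *degenerate* if the germs of the chart at those corners differ by a translation.

Put an $x$-point at the origin, and suppose that $D>0$ to its northeast. Let $p>0$ be the least integer such that $D$ vanishes northeast of $(p,0)$. Suppose that the chart covers $[0,p]\times[0,k]$, with no $x$-point in $(0,p]\times(0,k]$. Apply (3) to corners just northeast of $(t,0),(p,0),(t,k),(p,k)$. It shows that $D>0$ northeast of $(t,k)$ for $0\le t<p$, so the chart extends over another row.

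The $\beta$ curves are arcs, so this sweep ends. It yields a positive box with NE corner $(a,b)$, where $a\le p$ and $(0,p]\times(0,b)$ contains no $x$-point.

We next find a nondegenerate positive box. Choose the origin in $x-y$, with the $y$-point of its $\alpha$ arc to the right. Then $D>0$ to the northeast, and $D$ does not jump across the negative horizontal axis. If the sweep gives a degenerate box, its translate lies southwest of the origin, so we can also sweep southwest. This gives $p'\ge a$ and a corner $(-a',-b')$ with $b'\le b$.

If the second box is degenerate too, symmetry gives $b'=b$. Then $[-p',p-a]\times(-b,0)$ contains no $x$-point. Apply (3) to this box, made slightly wider and slightly shorter. Its NW multiplicity is zero. After translation by $(a,b)$, we see that its SE multiplicity is zero and its SW multiplicity is positive. This contradicts (3).

Now let $R=[0,a]\times[0,b]$ be a nondegenerate positive box of least height. It contains no further $x$-point. One on a side is excluded by (1), and one inside would give two lower positive boxes, not both degenerate.

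Suppose that distinct points of $R$ have the same image, and take $g$ from (2). The chart extends over $gR=R+(u,v)$, which is also positive.

- If $uv\ge0$ and $(u,v)\ne0$, an $x$-corner of $gR$ lies in $R$. This forces $g$ to be translation by $\pm(a,b)$, making $R$ degenerate.
- If $uv<0$, the part of $R\cup gR$ in their common horizontal band is a positive box of height $b-|v|$, which is nonzero by (1). Its $x$-corners either have the same germs as those of $R$ or differ by a half-turn. It is thus nondegenerate, contrary to minimality.

So $g$ is the central half-turn of $R$. The image of $R$ is therefore a polygon. ∎

It follows that the covering relations are exactly the polygons, and that $\mu$ grades the poset. We label them by slopes, in the manner of Dyer's reflection orders [Dy].

Orient the $\alpha$ arcs. Let $d_i(D)$ be the signed distance along $\alpha_i$ from the initial generator of $D$ to the terminal one. For small $\varepsilon>0$ and nonzero $D\ge0$, put
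$$\lambda(D)=-\frac{\sum_i\varepsilon^i d_i(D)}{\operatorname{area}(D)}.$$

Draw a polygon $r$ as a box. Its *target* is its NE corner if $r$ is a rectangle, and its center if $r$ is a bigon. Let $\eta(r)$ be the height of the target above the base. If $\alpha_i$ is the first arc containing a side of $r$, then
$$\lambda(r)=\mp\varepsilon^i\big(1/\eta(r)+O(\varepsilon)\big),$$
with the minus sign when $r$ moves the point on $\alpha_i$ forward.

**Lemma 4.2.** *At most one chain of polygons from $x$ to $y$ has weakly increasing labels.*

*Proof.* We prove this for chains with no sides on $\alpha_1,\dots,\alpha_{i-1}$, by downward induction on $i$. Such a chain starts with polygons $r_1,\dots,r_l$ that move the point on $\alpha_i$ forward, with $\eta$ weakly increasing. Next come polygons fixing that point, and then polygons moving it backward.

Develop $\alpha_i$ along the horizontal axis, with its $x$-point at the origin. The boxes of $r_1,\dots,r_l$ stand side by side on an interval $[0,p]$. Let $R=[0,a]\times[0,b]$ be the first box, and let $x'$ be the generator after $r_1$. A *mark* for $x$ is a cone point or an $x$-point not lying over $\alpha_i$.

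*Claim A. The target of $r_1$ is the only mark in $(0,p]\times(0,\eta(r_1)]$.*

We use induction on $l$. Any other such mark $q$ lies to the right of $R$. If $q$ is also a mark for $x'$, it is the target of $r_2$ by induction. The two targets then have equal height, contrary to (1).

Otherwise $r_1$ is a rectangle, and $q$ has the same image as its NE corner. By (1), $q$ is lower than that corner. If the two germs differ by a half-turn, their midpoint is a cone point. If they differ by a translation, $q-(a,0)$ has the same image as the NW corner of $R$. It lies to the right of $R$, since $r_1$ is embedded. Either way we have a mark for $x'$ in $(a,p]\times(0,\eta(r_2))$, contrary to induction.

*Claim B. No $r_j$ contains the edge $e$ of $\alpha_i$ just to the right of $p$.*

By discarding initial polygons, it suffices to treat $r_1$. Suppose that a copy $[u,u+a]\times[-v,b-v]$ of $R$ contains $e$. Since $e$ is not on a side of $r_1$, we have $0<v<b$. Since $r_1$ is embedded with a corner at $(a,0)$, the copy misses that point. Hence $a<u\le p$.

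The NW corner $q=(u,b-v)$ of the copy is an $x'$-point. If $r_1$ is a rectangle and the copy is a translate, then $q$ is a mark for $x'$ below height $\eta(r_1)$. Otherwise $q$ is the image of $(a,0)$ under a half-turn whose center lies below that height. Continuing vertically from $(a,0)$ and then horizontally, (2) shows that the center is a cone point. Both cases contradict Claim A for $r_2,\dots,r_l$.

Reversing the orientation of $\Sigma$ and reading the chain from $y$ gives both claims for the backward polygons. The middle polygons miss $(p,0)$, which is a stationary point of their generators. Thus $D(x,y)$ vanishes beside $e$ and is positive above $(0,p)$, so $D(x,y)$ determines $p$. Claim A now determines the forward polygons one at a time, and likewise the backward ones. The middle of the chain is unique by induction. ∎

*Proof of Proposition 2.2.* Reversing all the $\alpha$ orientations gives Lemma 4.2 for weakly decreasing chains. By (H1) and $\partial^2=0$, an interval of length two has at least two maximal chains. It therefore has exactly two, one strictly increasing and one strictly decreasing. The value of $\lambda$ on the total domain is a weighted mean of the labels of either chain. So the increasing chain has the smaller first label.

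In any interval, a lexicographically least chain consequently has no descent, and it is the unique weakly increasing chain. This is the definition of an EL-labeling, and such a labeling makes every interval shellable [Bj1]. If a shellable interval has exactly two middle elements in each subinterval of length two, then its open part is a PL sphere [DK, Bj2]. ∎

**Corollary 4.3.** *The cellular complex of $X(W;z)$ is the subquotient of the Floer complex spanned by $W$.*

*Proof.* Orient the cells of $Y_z$ in order of dimension. In the quotient complex spanned by $\{u\ge z\}$, the Floer boundary of $u$ is a top-dimensional reduced cycle of the sphere $(z,u)$ with coefficients $\pm1$. It is thus a fundamental class, and we orient the cell of $u$ to match it. ∎

### 4.2. Completions and the proof of Proposition 2.4

We allow one circle in the next two lemmas, because we will need to slide curves over it.

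**Lemma 4.4.** *Let $G$ be nice with at most one circle $c$, whose tails start from tips. For each $m$ there is a nice extension $G^+$, with generators $w=w_0,\dots,w_m$ for the new arcs, such that each $D(x\cup w_{j-1},x\cup w_j)$ is nonnegative and equals $1$ on every inner region of $G$ other than the two tips. During their isotopy, the new arcs avoid the tails and the intersection points of $G$.*

*Proof.* Let $N$ be a thin neighborhood of the curves and inner regions. Cut it off just short of $\partial\Sigma$ at each end of an arc. Also cut it straight across each tip, parallel to the edge not on $c$. The sides of $\partial N$ then alternate in color. A side parallel to a curve takes that curve's color, and a *cap* across the end of an arc takes the other color.

Orient the curves, and prolong each side of $N$ to a segment as follows.

- Prolong a cap slightly at both ends.
- Prolong a side parallel to a curve $\delta$ forward along $\delta$, until it next leaves $N$ in an outer region. Prolong it backward to just past the initial cap of $\delta$. If $\delta=c$, go back instead until it leaves $N$ beside the tip carrying the tail on that side.
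- On each side of $\delta$, put later sides of $N$ closer to $\delta$. For $c$, count from the tail.

Segments of one color are disjoint, and all segments end just outside $N$ in outer regions. The corners of $N$ remain accessible from $\partial\Sigma$. Since the segments run parallel to the curves or across their ends, they cut $N$ and the tips into squares and bigons.

Replace each segment by a thin loop around it, with $\partial N$ on the inner strand. The corners of $N$ are alternately initial and terminal. Join the initial corners to $\partial\Sigma$ by disjoint paths in the outer regions, missing the tails. Open the two loops at each initial corner into arcs, using thin tubes along its path. This creates only squares, bigons and outer regions.

Shrinking each segment toward its initial corner moves the new arcs into half-disks about the paths. So we have a nice extension, and $N$ is a domain from the initial corners $w_0$ to the terminal corners $w_1$. For general $m$, take $m$ parallel copies of each new arc and use them in turn. ∎

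For an arc diagram, choose $m$ to bound all multiplicities of the domains $D(x,y)$. Then $x_0\cup w_m$ is a lower bound for $W$, for any $x_0$ in the class. Hence completions exist.

For an extension $G^+$, we will use sets $Z$ that meet every inner region and contain a point in each quadrant at each point of $w$. Let $V\subset\mathbb Z^Z$ be the convex set on which the coordinates near $w$ take the same values as on $W$. Then $h^{-1}(V)=W$.

**Lemma 4.5.** *Let $G_0,G_1$ have at most one circle $c$. Suppose that they are related by isotopies and handleslides of arcs over $c$, and fix corresponding classes. Given extensions $G_i^+$, there are sets $Z_i$ as above and filtered spectra $F_i'$ such that:*

- *the cellular complex of $F_i'$ is filtered chain homotopy equivalent to $CF(G_i^+)$ in the class containing $W_i$;*
- *$F_0'(V_0)=F_1'(V_1)$.*

*Proof.* Shrink the half-disks of each extension until they are avoided by the other extension, by its isotopy, and by the moves from $G_0$ to $G_1$. Add to each $G_i^+$ the new arcs of the other extension, left in their half-disks. Call the result $E_i$.

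We can pass from $E_0$ to $E_1$ by retracting one set of new arcs, performing the moves, and expanding the other set. This fixes a neighborhood of both chosen generators of the new arcs. Let $Z_*$ consist of four points around each of their components. Choose $Z_i\supset Z_*$ meeting every inner region of $E_i$.

Perform the handleslides first, along thin bands avoiding $Z_0$, and call the resulting $\alpha$ curves $\boldsymbol\alpha'$. The rest of their motion is an ambient isotopy $\varphi_t$ fixing $Z_*$. After perturbing $Z_0-Z_*$, we may assume that it misses the tracks of $\varphi_1^{-1}(Z_1)$. By isotopy extension, there is an isotopy $\psi_t$ that fixes $Z_0$ and agrees with $\varphi_t$ on $\varphi_1^{-1}(Z_1)$.

The curves $\psi_1(\boldsymbol\alpha')$ are isotopic to $\boldsymbol\alpha'$ away from $Z_0$. They are also isotopic to $\varphi_1(\boldsymbol\alpha')$ away from $Z_1$, through $\psi_1\psi_t^{-1}\varphi_t(\boldsymbol\alpha')$. Treat the $\beta$ curves in the same way and apply Lemma 3.2. We obtain one nice diagram $K$, related to each $E_i$ by moves avoiding $Z_i$.

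Unroll the circle of $K$, if there is one, so that all generators fit, and choose a completion. By Lemma 3.1 and Corollary 4.3, we get a filtered spectrum $F'$ with cellular complex $CF(K)$. Let $F_i'$ be its subquotient on which the coordinates near the added generator of $E_i$ take the values they have when that generator is present. The first assertion follows from (H3).

Finally, $F_i'(V_i)$ consists of the cells in one class of $K$ punctured at $Z_*$. The moves from $E_0$ to $E_1$ identify the punctured classes of $W_0$ and $W_1$, and this identification does not depend on the choice of isotopy. So the two classes of $K$ agree. ∎

*Proof of Proposition 2.4.* Apply Lemma 4.5 to completions $(G_i^+,z_i)$ of isotopic arc diagrams. Put $U_i=\{a:a\ge h(z_i)\}$. For $u>z_i$, the cells of $[z_i,u]$ form the suspension of a ball, which is acyclic. Lemma 3.3 therefore applies to the shifted suspension spectrum of $Y_{z_i}$ and to $F_i'(U_i)$. It gives
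$$X(W_i;z_i)\simeq F_i'(V_i\cap U_i)\simeq F_i'(V_i).$$
The second equivalence holds because $V_i-U_i$ contains no generator of $G_i^+$, so its subquotient is acyclic. The right side is the same for $i=0,1$. ∎

### 4.3. Heegaard moves and the proof of Proposition 2.6

With one circle present, $W$ need not have a lower bound. We use several lower bounds arranged in a row.

**Lemma 4.6.** *Let $G_0,G_1$ be nice diagrams with one circle $c$, whose tails start from tips. Suppose that, ignoring these tails, they are related by isotopies and handleslides of arcs over $c$. Then $X(\hat G_0,\hat{\mathfrak s}_0)\simeq X(\hat G_1,\hat{\mathfrak s}_1)$ for any spirals and any lifts of corresponding classes of depth at least two.*

*Proof.* Consider either diagram and omit its index. The starting points of the tails divide the universal cover of $c$ into consecutive intervals $I_k$. Let $\kappa(x)=k$ when the lifted $c$-component of $x$ lies in $I_k$.

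The tips lie on opposite sides of $c$ and face outer regions. Hence, for a suitable parity of the numbering, $D(x,y)$ is nonnegative on both tips exactly when
$$\kappa(x)=\kappa(y),\qquad\text{or}\qquad \kappa(x)\text{ is odd and }\kappa(y)=\kappa(x)\pm1.\tag{$*$}$$

Let $C$ bound the multiplicities of all $D(x,y)$, and take $G^+$ from Lemma 4.4 with $m=2C$. The tails still lie in outer regions, so $(*)$ holds whenever $x\ge y$ in $G^+$.

For each value $k$ of $\kappa$ on $P(G,\mathfrak s)$, choose $x_k$ with $\kappa(x_k)=k$. Put
$$z_k=\begin{cases}x_k\cup w_C&k\text{ odd},\\ x_k\cup w_{2C}&k\text{ even},\end{cases}\qquad U_k=\{a:a\ge h(z_k)\}.$$
For odd $k$ we have $z_k\ge z_{k\pm1}$, whenever these are defined. The elements of $W$ above $z_k$ are those with $\kappa=k$ if $k$ is odd, and those with $|\kappa-k|\le1$ if $k$ is even.

Unroll $c$ in $G^+$, and complete the result using Lemma 4.4. This gives a filtered spectrum $F$ for the whole lifted class. The final diagram is also a completion of $\hat G$, so $F(V)=X(\hat G,\hat{\mathfrak s})$.

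By $(*)$ and the depth assumption, every generator of $G^+$ above some $z_k$ fits. Thus $F(U_k)$ realizes the corresponding quotient of $CF(G^+)$. Its intervals $[z_k,u]$ are acyclic for $u>z_k$, by Lemma 3.1 and Proposition 2.2.

Take $F'$ from Lemma 4.5. Lemma 3.3 gives filtered equivalences $f_k:F(U_k)\to F'(U_k)$. The quotient maps from even indices to adjacent odd indices form a disjoint union of zigzags. By the uniqueness in Lemma 3.3, the $f_k$ commute with these maps up to sign and filtered homotopy. We remove the signs successively along each zigzag. A zigzag has no composable arrows, so no higher homotopies are needed, and
$$\operatorname{holim}_k F(V\cap U_k)\simeq\operatorname{holim}_k F'(V\cap U_k).$$

A generator of $W$ occurs either at one even index, or at one odd index and its neighbors. It therefore contributes exactly one copy of $\mathbb Z$ to the homotopy limit. Filtering by generators shows that $F(V)$ maps to the left side by a homology isomorphism. The filtered chain equivalence with $CF(G^+)$ gives the same conclusion for $F'(V)$ and the right side.

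Hence $X(\hat G,\hat{\mathfrak s})\simeq F'(V)$, which is the same spectrum for $G_0$ and $G_1$. ∎

*Proof of Proposition 2.6 and Theorem 1.1.* Lemma 3.1 and Corollary 4.3 identify the homology with $SFH$. If it vanishes, all the spectra are contractible, so assume that it does not.

*Isotopies.* Isotopic diagrams with tails have isotopic unrollings, and Proposition 2.4 applies. The correspondence of lifts commutes with shifts by full turns, so it changes depths by a bounded amount. The same holds for the handleslides below.

*Spirals and lifts.* Fix a circle $c$. Isotope to a nice diagram in which its tails start from tips, and unroll the other circles. Lemma 4.6 lets us change the spiral and lift at $c$. Doing this for each circle in turn connects any two sufficiently deep choices.

*Tails.* The same argument lets us change the tails of one circle. Such changes connect any two systems of tails. Indeed, if two systems of one color cross, take the crossing nearest $\partial\Sigma$ on a tail of the second system. Reroute the first system's tail from there, parallel to the second. This lowers the number of crossings, and disjoint systems can be exchanged tail by tail.

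*Handleslides.* Suppose that $c'$ slides over $c$. Choose tails for the circles other than $c$ that avoid the slide, and choose tails for $c$ separately in the two diagrams. Once the other circles are unrolled, the diagrams differ by isotopies and by sliding each turn of $c'$ over $c$. Lemma 4.6 applies.

*Stabilizations.* Choose a completion, and stabilize near $\partial\Sigma$ away from it. The intersection points of the two new spirals lie in distinct classes. Adjoining one of them changes none of the posets.

Invariance now follows from (H2). ∎

## 5. Proof of Theorem 1.2

After barycentric subdivision, every finite spectrum is a shift of the suspension spectrum of a finite flag complex $\Delta$. Number its vertices $1,\dots,n$. Its faces are the sets containing no non-edge.

In a disk, draw $n$ disjoint pairs of arcs $\alpha_v,\beta_v$, each pair meeting twice and bounding a bigon $B_v$. For each non-edge $u<v$, do the following.

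- Attach a band to the boundary. Push a finger of $\alpha_u$ over it and across $\beta_v$, so that the enlarged $B_u$ overlaps $B_v$ in a small bigon.
- Cut a hole in this overlap, and surround it by an $\alpha$ circle $c_{uv}$.
- Draw a $\beta$ arc $b_{uv}$ from the hole, across $c_{uv}$, $\alpha_u$ and $\alpha_v$, to the boundary.

Let $Z$ consist of one point in each $B_v$, away from the overlaps.

Every generator contains all the points $c_{uv}\cap b_{uv}$. Since $\alpha_u$ meets $\beta_v$ only if $u\le v$, its other points are one corner of each $B_v$. So generators correspond to subsets $\sigma\subset\{1,\dots,n\}$, recording the initial corners, and $h(\sigma)$ is the indicator function of $\sigma$.

Sliding $\alpha_u$ and $\alpha_v$ over $c_{uv}$ along $b_{uv}$ lets us retract the fingers, away from $Z$. This leaves disjoint bigons, whose complex is the augmented chain complex of a simplex. Both complexes have one generator at each occupied level, so the equivalence in (H3) is a filtered isomorphism.

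Now unroll each $c_{uv}$ into a long spiral, with its inner tail running directly to the hole. Choose the direction so that adding $u$ or $v$ to $\sigma$ moves the lifted point one turn inward. Lift $\varnothing$ to the second intersection point from the inner end of each spiral. Then $\sigma$ fits exactly when it contains no non-edge, that is, when $\sigma\in\Delta$.

No generator in this class uses an outer tail. The boundary of a domain from such a generator to $\hat\varnothing$ would traverse nearly the whole spiral, giving a large multiplicity just outside it. That multiplicity is bounded independently of the spirals, since the rest of $b_{uv}$ reaches the boundary after boundedly many crossings with arcs.

By Lemma 3.1, the Floer complex of this class is the augmented chain complex of $\Delta$, filtered by $h$. Use Lemma 3.2 to obtain a nice arc diagram $K$ by an isotopy avoiding $Z$. Put $F'=X(K,\hat{\mathfrak s})$ and $U=\{a:a\ge0\}$. By (H3), the quotient map $F'\to F'(U)$ is an equivalence.

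Let $F$ be the suspension spectrum of the unreduced suspension of $\Delta$, with the cell of each face $\sigma$ at level $h(\sigma)$. For nonempty $\sigma$, the subcomplex $F([0,h(\sigma)])$ is the suspension of a simplex. Lemma 3.3 gives $F\simeq F'$, up to a shift.

Finally, close the arcs of $K$ through bands. The result is a nice diagram for a balanced sutured manifold $(M,\gamma)$ with $H_2(M)=0$. Give each circle tails inside its band. No domain has boundary passing through a band. So by Lemma 3.1, a completion of $K$ becomes a completion of the unrolled diagram with the same poset. Hence $\mathcal X(M,\gamma,\mathfrak s)\simeq F'$ for the corresponding $\mathrm{Spin}^c$ structure $\mathfrak s$. ∎
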